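\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\la}{\lambda}
\newcommand{\ul}{\underline}
\newcommand{\bG}{\overline\Gamma}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Augmented Hessian equations]{Second derivative estimates for augmented Hessian equations with general right hand side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global second derivative estimates for admissible solutions of the equation $S_k[D^2u-A(x,u,Du)]=B(x,u,Du)$ for every $2\le k\le n$, with $A$ regular and $B$ an arbitrary positive $C^2$ function. This removes the convexity of $B^{1/k}$ in the gradient from the theorems of Jiang, Trudinger and Yang. For $A=0$ it answers, for all $k$, the Hessian form of a question of Guan, Li and Li, which was known for $k=2$ and for $k\ge n/2$. The proof rests on a Liouville theorem for Lipschitz solutions of $S_k[D^2v]=0$ and on a nonlocal term in the auxiliary function.
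\end{abstract}

\maketitle

\section{Introduction}

This paper concerns {\it a priori} second derivative bounds for the augmented Hessian equation
\begin{equation}\label{eq}
S_k[D^2u-A(x,u,Du)]=B(x,u,Du)\quad\text{in }\Omega,
\end{equation}
subject to the Dirichlet condition
\begin{equation}\label{bc}
u=\varphi\quad\text{on }\partial\Omega .
\end{equation}
Here $2\le k\le n$, the domain $\Omega\subset\R^n$ is bounded, and $S_k[W]=S_k(\la)$ is the $k$-th elementary symmetric function of the eigenvalues $\la$ of $W$. The symmetric matrix $A$ and the scalar $B$ are functions of $(x,z,p)\in\bar\Omega\times\R\times\R^n$. We write $A_{ij}^l=D_{p_l}A_{ij}$ and $A_{ij}^{lm}=D^2_{p_lp_m}A_{ij}$. The matrix $A$ is \emph{regular} if
\begin{equation}\label{reg}
A_{ij}^{lm}(x,z,p)\,\xi_i\xi_j\eta_l\eta_m\ge0\qquad\text{whenever }\xi\perp\eta .
\end{equation}
This is the weak form of the Ma--Trudinger--Wang condition from optimal transportation \cite{MTW,TW}.

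For regular $A$, Jiang, Trudinger and Yang \cite{JTY} reduced the second derivative estimate for \eqref{eq} to the boundary, and completed it when there is a subsolution. They assumed that $B^{1/k}$ is convex in $p$. The later extensions to general concave operators, by Guan and Jiao \cite{GJ} and by Jiang and Trudinger \cite{JT2,JT}, also assume a convex right hand side. The assumption is not needed when $k=n$ \cite{JTY0}, or when \eqref{reg} holds strictly \cite[Remark 3.1]{JTY}. For Hessian quotients it cannot simply be dropped \cite{GRW}.

Whether it can be dropped for $S_k$ has been open even when $A=0$, where the question was posed by Guan, Li and Li \cite[Remark 3.5]{GLL} together with its analogue for prescribed curvature. Guan, Ren and Wang \cite{GRW} treated $k=2$, and convex solutions for all $k$; for semiconvex solutions see also \cite{Zh}. Ren and Wang \cite{RW1,RW2} treated $k=n-1$ and $k=n-2$. Recently Yan \cite{Yan} obtained the estimate for $k\ge n/2$, and Yang \cite{Yang} independently obtained the curvature estimate for $k>n/2$. Related estimates on closed manifolds are in \cite{Q}. To our knowledge the range $3\le k<n/2$ has remained open. We settle the problem for equation \eqref{eq} for all $k$ and all regular $A$.

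Let $\Gamma_k=\{\la\in\R^n: S_j(\la)>0,\ 1\le j\le k\}$. We use the same symbol for the set of symmetric matrices with eigenvalues in $\Gamma_k$. A function $u$ is \emph{admissible} if $D^2u-A(x,u,Du)\in\Gamma_k$. We write $|u|_1=\sup_\Omega(|u|+|Du|)$, and $|X|$ for the operator norm of a matrix.

\begin{theorem}\label{T1}
Let $\Omega$ be a bounded Lipschitz domain. Let $A,B\in C^2(\bar\Omega\times\R\times\R^n)$, with $A$ regular and $B>0$, and let $u\in C^4(\Omega)\cap C^2(\bar\Omega)$ be an admissible solution of \eqref{eq}. Suppose that there are $\ul u\in C^2(\bar\Omega)$ and $\delta_0>0$ with
\begin{equation}\label{adm}
D^2\ul u-A(x,u,D\ul u)-\delta_0I\in\Gamma_k\quad\text{in }\bar\Omega .
\end{equation}
Then
\begin{equation}\label{main}
\sup_\Omega|D^2u|\le C\Big(1+\sup_{\partial\Omega}|D^2u|\Big),
\end{equation}
where $C$ depends only on $n,k,A,B,\Omega,\delta_0,|\ul u|_1$ and $|u|_1$.
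\end{theorem}

The functions $A$ and $B$ enter the constant only through their $C^2$ norms and the minimum of $B$ on a compact set determined by $|u|_1$ and $|\ul u|_1$. If $A$ is independent of $z$, then \eqref{adm} is the hypothesis of \cite[Theorem 1.1]{JTY}. If $A$ is nondecreasing in $z$, as in \cite[Section 5]{JTY}, then any function that is admissible in $\bar\Omega$ and lies above $u$ will serve. For $A=0$ we may take $\ul u=|x|^2$. Thus \eqref{main} holds for all admissible solutions of $S_k[D^2u]=B(x,u,Du)>0$, which answers the Hessian question of \cite{GLL}.

\begin{theorem}\label{T2}
Under the hypotheses of Theorem \ref{T1}, suppose also that $\partial\Omega\in C^4$, $\varphi\in C^4(\partial\Omega)$, $u=\ul u=\varphi$ on $\partial\Omega$, and $\ul u\le u$ in $\Omega$. Then
\[
\sup_\Omega|D^2u|\le C,
\]
where $C$ depends on the same quantities and on $\varphi$.
\end{theorem}

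By the comparison principle, $\ul u\le u$ is automatic if $\ul u$ is a subsolution, that is, if $S_k[D^2\ul u-A(x,u,D\ul u)]\ge B(x,u,D\ul u)$. So Theorem \ref{T2} contains \cite[Theorem 1.2]{JTY} without its convexity hypothesis. It leads to the following existence theorem; compare \cite[Theorem 1.2]{JT}, where the right hand side is convex.

\begin{theorem}\label{T3}
Let $\partial\Omega$, $\varphi$, $A=A(x,p)$ and $B=B(x,p)>0$ be smooth. Assume that $A$ is regular, that $-A(x,0)\notin\Gamma_k$ for all $x\in\Omega$, and that $|A|+B^{1/k}=o(|p|^2)$ uniformly in $x$ as $|p|\to\infty$. If there is an admissible subsolution $\ul u\in C^\infty(\bar\Omega)$ with $\ul u=\varphi$ on $\partial\Omega$, then \eqref{eq}--\eqref{bc} has a unique admissible solution $u\in C^\infty(\bar\Omega)$.
\end{theorem}

We describe the proof of Theorem \ref{T1}. Let $\la_1\ge\dots\ge\la_n$ be the eigenvalues of $D^2u-A$. Without convexity of $B$ one must use the auxiliary function $\log\la_1+\frac a2|Du|^2$ with $a$ large. As in Chou and Wang \cite{CW}, we distinguish two cases at its maximum. If $\la_k\ll\la_1$, the resulting third order terms are controlled by a concavity inequality of the type found in \cite{Zh,DXZ}. If $\la_k$ is comparable to $\la_1$, the inequality of \cite{Yan} is strong enough only for $k\ge n/2$, and we argue differently. We prove that a Lipschitz entire solution of $S_k[D^2v]=0$ depends on at most $k-1$ variables, up to an affine function. Hence, at the scale $1/\sup|D^2u|$, the difference quotients of $Du$ nearly lie in a space of dimension $k-1$, whereas $D^2u$ has $k$ large eigenvalues at the point in question. We add to the auxiliary function a nonlocal term that measures this discrepancy. It gives a large gain in the second case and costs almost nothing in the first.

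The Liouville theorem is used through a compactness argument, so the constant in \eqref{main} is not explicit. That argument and the nonlocal term need the Lipschitz condition on $\partial\Omega$, which does not appear in \cite[Theorem 1.1]{JTY}. We do not treat the prescribed curvature equation.

Section \ref{S2} contains the barrier and the algebraic lemmas. The Liouville theorem is proved in Section \ref{S3}. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6} respectively.

\section{Preliminaries}\label{S2}

We write $(\la|i)$ and $(\la|ij)$ for the vector $\la$ with the indicated entries deleted. The following facts are standard \cite{CNS,HS,W}. The set $\Gamma_k$, of vectors or of matrices, is an open convex cone containing the positive cone, and $S_k=0$ on its boundary. If $\la\in\Gamma_k$ then $(\la|i)\in\Gamma_{k-1}$, and the restriction of a matrix in $\Gamma_k$ to a hyperplane lies in $\Gamma_{k-1}$. The functions $\log S_k$ and $S_k/S_{k-1}$ are concave and nondecreasing on $\Gamma_k$. For $X\in\bG_k$ and $t\ge0$ we have $S_k[X+tI]\ge t^k$. Finally, for all $\la$,
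\begin{equation}\label{id}
\sum_i\la_i^2S_{j-1}(\la|i)=S_1S_j-(j+1)S_{j+1}.
\end{equation}

Let $u$ be as in Theorem \ref{T1}. Put $W=\{w_{ij}\}=D^2u-A(x,u,Du)$, with eigenvalues $\la_1\ge\dots\ge\la_n$, and write \eqref{eq} as
\[
F(W):=\log S_k[W]=\psi(x,u,Du),\qquad \psi=\log B .
\]
With $F^{ij}=\partial F/\partial w_{ij}$ we set
\begin{gather*}
\cL=F^{ij}(D_{ij}-A_{ij}^lD_l)-\psi_{p_l}D_l,\\
\cT=\sum_iF^{ii},\qquad \cE=F^{ij}w_{il}w_{jl},\qquad |\xi|_F^2=F^{ij}\xi_i\xi_j .
\end{gather*}
Recall that $F^{ij}w_{ij}=k$ and that $F^{ij}X_{ij}\ge0$ for $X\in\bG_k$. In coordinates with $W=\operatorname{diag}(\la_1,\dots,\la_n)$, the matrix $F^{ij}$ is diagonal, $0<F^{11}\le\dots\le F^{nn}$ and $\cE=\sum F^{ii}\la_i^2$. The equation and \eqref{reg} keep their form under rigid motions. Positive constants $c,C$ depend only on the quantities listed in the theorem being proved.

The first lemma is the barrier construction of \cite{JTY0,JTY,JT2}. We include its proof because we need the inequality \eqref{A3} again.

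\begin{lemma}\label{Lbar}
For $h\in\R^n$ with $|h|\le C$,
\begin{equation}\label{A3}
F^{ij}\big[A_{ij}(x,u,Du+h)-A_{ij}(x,u,Du)-A_{ij}^l(x,u,Du)h_l\big]\ge-C|h|\,\cT^{1/2}|h|_F .
\end{equation}
Moreover there are positive constants $K,\epsilon_1$ such that $\phi=\exp(K(\ul u-u))$ satisfies
\begin{equation}\label{bar}
\cL\phi\ge\epsilon_1\cT-C .
\end{equation}
\end{lemma}

\begin{proof}
Split a unit vector $\xi$ into its components parallel and orthogonal to $h$. Then \eqref{reg} gives $A_{ij}^{lm}\xi_i\xi_jh_lh_m\ge-C|h||\xi\cdot h|$. Summing over the eigenvectors of $F^{ij}$, and using Taylor's formula and the Cauchy--Schwarz inequality, we get \eqref{A3}.

Now take $h=D(\ul u-u)$. By \eqref{adm} and \eqref{A3},
\[
\cL(\ul u-u)\ge\delta_0\cT-C-C\cT^{1/2}|h|_F\ge\tfrac12\delta_0\cT-C-C|h|_F^2 .
\]
Since $\cL\phi=K\phi\,[\cL(\ul u-u)+K|h|_F^2]$, we obtain \eqref{bar} for $K$ large.
\end{proof}

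In the next two lemmas the constants depend only on $n$ and $k$. For $\la\in\bG_k$ with $\la_1\ge\dots\ge\la_n$ we put
\[
\Pi=\la_1\cdots\la_{k-1},\qquad \hat\la_i=\max\{\la_i,\la_k\}.
\]
For $i\ge k$, the last inequality below is due to Lin and Trudinger \cite{LT}.

\begin{lemma}\label{Lalg}
Let $1\le k\le n$, $\la\in\bG_k$ and $\sigma_i=S_{k-1}(\la|i)$. Then $\la_k\ge0$, $|\la_i|\le n\hat\la_i$, and
\begin{equation}\label{alg}
\la_1\sigma_1\ge cS_k,\qquad \sum_i\la_i^2\sigma_i\le C\la_1^2\sigma_1,\qquad \hat\la_i^2\sigma_i\ge c\,\Pi\la_k^2\quad(1\le i\le n).
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume $\la\in\Gamma_k$. Deleting the $k-1$ largest entries gives $\la_k+\dots+\la_n>0$, which implies the first two assertions. The inequalities \eqref{alg} are clear for $k=1$.

Let $k\ge2$ and $\sigma_{1i}=S_{k-2}(\la|1i)>0$, so that $\sigma_i=\sigma_1+(\la_1-\la_i)\sigma_{1i}$. Apply \eqref{id} to $(\la|1)$ and use $S_k(\la|1)=S_k-\la_1\sigma_1$. This gives
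\begin{equation}\label{alg2}
kS_k+\sum_{i>1}\la_i^2\sigma_{1i}=\big(S_1(\la|1)+k\la_1\big)\sigma_1\le(n+k)\la_1\sigma_1 ,
\end{equation}
and the first two inequalities follow. We prove the third by induction on $k$. Applied to $(\la|1)$, it gives $\la_1\la_i^2\sigma_{1i}\ge c\,\Pi\la_k^2$ for $2\le i\le k$. With \eqref{alg2} this proves the case $i=1$. For $2\le i\le k$ we then have
\[
\la_i^2\sigma_i=\la_i^2\sigma_1+(\la_1-\la_i)\la_i^2\sigma_{1i}
\ge c\Big(\frac{\la_i^2}{\la_1^2}+1-\frac{\la_i}{\la_1}\Big)\Pi\la_k^2\ge\frac{3c}4\,\Pi\la_k^2 .
\]
For $i>k$ we use $\sigma_i\ge\sigma_k$.
\end{proof}

Since $\sum\sigma_i=(n-k+1)S_{k-1}$, it follows that in $\Gamma_k$
\begin{equation}\label{size}
c\,\Pi\le\sigma_k\le CS_{k-1}\le C\Pi,\qquad S_k\le C\Pi\la_k .
\end{equation}
For our solution $c\le S_k\le C$. Hence $\la_1\ge c$ and $|D^2u|\le C\la_1$, and in diagonalizing coordinates
\begin{equation}\label{ET}
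F^{11}\ge\frac c{\la_1},\qquad c\la_1\le\cE\le CF^{11}\la_1^2,\qquad \la_k^2\cT\le C\cE,\qquad \cT^{k-1}\ge c\la_1 .
\end{equation}
For the last inequality, combine $\cT\ge c/\la_k$ with $\cT\ge c\la_1\la_k^{k-2}$. In particular $\cT\ge c$. Differentiating the equation once, we therefore get
\begin{equation}\label{Ldu}
|\cL D_lu|\le C\cT,\qquad \cL\big(\tfrac12|Du|^2\big)\ge\tfrac12\cE-C\cT .
\end{equation}

The next lemma is a variant of the concavity inequalities of Zhang \cite{Zh} and of Dong, Xu and Zhang \cite[Lemma 3.1]{DXZ}; see also \cite{GRW,Yan}. We can afford a small loss in the constant, and this allows a short proof.

\begin{lemma}\label{Lcon}
Let $2\le k\le n$ and $\epsilon\in(0,1)$. There is $\delta>0$, depending only on $n,k,\epsilon$, with the following property. If $\la\in\Gamma_k$, $\la_k\le\delta\la_1$ and $f_i=\partial_i\log S_k(\la)$, then for all $\xi\in\R^n$
\[
-\partial_\xi^2\log S_k(\la)+\frac2{\la_1}\sum_{i>1}f_i\xi_i^2\ge(1-\epsilon)\frac{f_1\xi_1^2}{\la_1}.
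\]
\end{lemma}

\begin{proof}
Normalize $\la_1=1$, and let $s=\la_k$ be small. Primes denote derivatives in the direction $\xi$. Put $J=\sum_{i>1}f_i\xi_i^2$ and $q=S_k/S_{k-1}$. Then $0<q\le Cs$, and $f_i=\partial_i\log S_{k-1}+q_i/q$ with both terms nonnegative. We treat the factors $S_{k-1}$ and $q$ separately.

\emph{Step 1.} Write $S_{k-1}(\la)=S_{k-2}(\la|1)(\la_1+t)$, where $t=S_{k-1}(\la|1)/S_{k-2}(\la|1)$. By \eqref{size} for $(\la|1)\in\Gamma_{k-1}$, we have $S_{k-2}(\la|1)\ge c\,\Pi$ and $0<t\le Cs$. For $i>1$, estimating monomials gives
\[
0\le t_i\le\frac{S_{k-2}(\la|1i)}{S_{k-2}(\la|1)}\le\frac{Cs}{\hat\la_i},
\]
while $f_i\ge cs/\hat\la_i^2$ by \eqref{alg} and \eqref{size}. Hence $(t')^2\le CsJ$. By the concavity of $t$ and of $\log S_{k-2}(\la|1)$,
\[
-(\log S_{k-1})''\ge(\xi_1+t')^2/(1+t)^2 .
\]
Since $\partial_1\log S_{k-1}=1/(1+t)\le1$, the Cauchy--Schwarz inequality gives
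\begin{equation}\label{st1}
(\partial_1\log S_{k-1})\,\xi_1^2\le(1+C\sqrt s)\big[-(\log S_{k-1})''+\sqrt s\,J\big].
\end{equation}

\emph{Step 2.} Let $\mu=(\la,-q)\in\R^{n+1}$. Since $S_k(\la,\tau)=S_{k-1}(\la)(q+\tau)$, we have $\mu\in\bG_k$ and $S_k(\mu)=0$. The $k$ largest entries of $\mu$ are $\la_1,\dots,\la_k$, and the others are $O(s)$. Put
\[
p_i=S_{k-1}(\mu|i),\qquad p_{ij}=S_{k-2}(\mu|ij),\qquad G(\eta,\zeta)=-\sum_{i\ne j}p_{ij}\eta_i\zeta_j .
\]
Then $p_i=S_{k-1}(\la)q_i$ for $i\le n$, and $p_{n+1}=S_{k-1}(\la)$. The hyperplane $\mathcal H=\{\sum p_i\eta_i=0\}$ thus consists of the vectors $\eta=(\xi,-q')$ with $\xi\in\R^n$. Differentiating $S_k(\la,-q(\la))=0$ twice, we find
\begin{equation}\label{Gq}
G(\eta,\eta)=-S_{k-1}(\la)\,q''\ge0\qquad\text{for }\eta=(\xi,-q').
\end{equation}

Let $E_i=S_k(\mu|1i)$ for $i>1$, and $\hat\mu_i=\max\{\mu_i,s\}$. Lemma \ref{Lalg} and an estimate of monomials give
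\[
p_i\ge c\,\Pi s^2/\hat\mu_i^2,\qquad |E_i|\le C\Pi s^3/\hat\mu_i,\qquad |S_{k+1}(\mu|1)|\le C\Pi s^3 .
\]
In particular $p_1\ge c\,\Pi s^2$ and $\sum_{i>1}E_i^2/p_i\le Cs^2p_1$. As $S_k(\mu|i)=-\mu_ip_i$, we have $S_{k+1}(\mu)=-p_1+S_{k+1}(\mu|1)$. So \eqref{id} gives
\[
\sum_i\mu_i^2p_i=\beta p_1,\qquad \beta=k+1+O(s).
\]
Therefore $\zeta=\beta e_1-(\mu_1^2,\dots,\mu_{n+1}^2)$ belongs to $\mathcal H$.

Next we have the identities
\[
\sum_{j\ne i}p_{ij}\mu_j^2=\big(S_1(\mu)+(k-1)\mu_i\big)p_i,\qquad p_{1i}=(1+\mu_i)p_i+E_i\quad(i>1).
\]
The first is \eqref{id} for $(\mu|i)$. The second follows by expanding $p_i$ and $S_k(\mu|i)=-\mu_ip_i$ in the entry $\mu_1=1$. They show that for $\eta\in\mathcal H$
\begin{equation}\label{Gz}
G(\zeta,\eta)=(\beta+k-1)p_1\eta_1-\sum_{i>1}v_i\eta_i,\qquad v_i=(\beta-k+1)\mu_ip_i+\beta E_i .
\end{equation}
Since $\sum_{i>1}\mu_i^2p_i=(\beta-1)p_1$, we have $\sum_{i>1}v_i^2/p_i\le(4k+Cs)p_1$. Taking $\eta=\zeta$ in \eqref{Gz} and using $|\mu_i|\le1$, we get
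\[
G(\zeta,\zeta)=(\beta+k-1)(\beta-1)p_1+\sum_{i>1}v_i\mu_i^2\le(2k^2+2k+Cs)p_1 .
\]
The form $G$ is nonnegative on $\mathcal H$, so \eqref{Gz} and the Cauchy--Schwarz inequality yield
\begin{align*}
(\beta+k-1)^2p_1^2\eta_1^2&\le\Big(G(\zeta,\zeta)+\frac12\sum_{i>1}\frac{v_i^2}{p_i}\Big)\Big(G(\eta,\eta)+2\sum_{i>1}p_i\eta_i^2\Big)\\
&\le(2k^2+4k+Cs)\,p_1\Big(G(\eta,\eta)+2\sum_{i>1}p_i\eta_i^2\Big).
\end{align*}
Now $\beta+k-1=2k+O(s)$, and $2k^2+4k\le4k^2$ because $k\ge2$. Take $\eta=(\xi,-q')$, divide by $p_1S_k(\la)$, and use \eqref{Gq} and $q\le\frac12$. We obtain
\begin{equation}\label{st2}
\frac{q_1}q\,\xi_1^2\le(1+Cs)\Big(-\frac{q''}q+\frac{2(q')^2}q+2J\Big)\le(1+Cs)\big[-(\log q)''+2J\big].
\end{equation}
The sum of \eqref{st1} and \eqref{st2} gives $f_1\xi_1^2\le(1+C\sqrt s)[-(\log S_k)''+2J]$, which proves the lemma.
\end{proof}

\section{A Liouville theorem}\label{S3}

A continuous function $v$ is a \emph{viscosity solution} of $D^2v\in\partial\Gamma_k$ if every $C^2$ function touching it from above has Hessian in $\bG_k$ at the contact point, and no $C^2$ function touching it from below has Hessian in $\Gamma_k$ there. This is the equation $S_k[D^2v]=0$ on the admissible branch. The notion is stable under locally uniform limits.

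We use the following consequence of the theorem of Alexandrov and the lemma of Jensen \cite[Theorem A.2 and Lemma A.3]{CIL}. If a semiconvex function has an interior maximum and $\theta>0$, then every neighbourhood of the maximum point contains a set of positive measure on which the function is twice differentiable with Hessian at most $\theta I$. In particular, a $C^{1,1}$ function with $D^2v\in\partial\Gamma_k$ almost everywhere is a viscosity solution.

\begin{theorem}\label{TL}
Let $v$ be a globally Lipschitz viscosity solution of $D^2v\in\partial\Gamma_k$ in $\R^n$. Then, after a rotation, $v$ is the sum of an affine function and a convex function of $x_1,\dots,x_{k-1}$.
\end{theorem}

Liouville theorems for \emph{bounded} solutions, and their use in blow-up proofs of gradient estimates, are due to Dinew and Ko\l odziej \cite{DK} and Sz\'ekelyhidi \cite{Sz}; see also \cite{FMW}. Our proof uses doubling of variables with a reflection, in the manner of Ishii and Lions \cite{IL}. It also uses the fact, familiar from gradient estimates \cite{CW}, that the equation does not degenerate in a direction of negative second derivative. We need this fact in the following form. For a unit vector $e$ and a symmetric matrix $X$, put $R=I-2e\otimes e$ and $X^e=\frac12(X+RXR)$.

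\begin{lemma}\label{Lneg}
If $X\in\bG_k$ and $X(e,e)\le-\kappa<0$, then $X^e+\kappa\,(e\otimes e-I/n)\in\bG_k$.
\end{lemma}

\begin{proof}
By approximation we may assume $X\in\Gamma_k$. Then $X^e\in\Gamma_k$, and $e$ is an eigenvector of $X^e$ with eigenvalue $X(e,e)$. Let $\mu(t)$, $0\le t\le\kappa$, be the eigenvalues of $X^e+t(e\otimes e-I/n)$, labelled so that $\mu_n(t)\le0$ belongs to $e$. As long as $\mu(t)\in\Gamma_k$ we have $S_{k-1}(\mu)\le S_{k-1}(\mu|n)$, and so
\[
\frac d{dt}S_k(\mu)=S_{k-1}(\mu|n)-\frac{n-k+1}nS_{k-1}(\mu)\ge0 .
\]
Hence $\mu(t)$ cannot reach $\partial\Gamma_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TL}]
\emph{Step 1.} Suppose that a solution $v$ has Lipschitz constant $L$, is nonincreasing in the direction of a unit vector $e$, and satisfies $v(e)\le v(0)-\delta$ for some $\delta>0$. We claim that
\begin{equation}\label{hopf}
v(\tau e)\le v(0)-c\tau\quad\text{for }0\le\tau\le1,\qquad c=c(n,L,\delta)>0 .
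\end{equation}
Put $\rho=\delta/(4L)$, $\beta=4n/\rho^2$ and $\epsilon=\frac12\delta\exp(-\beta)$. On the cylinder $\{|y|\le\rho,\ 0\le\tau\le1\}$ consider
\[
Z(y,\tau)=v(y+\tau e)-v(y)+\epsilon\big[\exp\big(\beta(\tau-|y|^2/\rho^2)\big)-1\big].
\]
Where $\tau=0$ or $|y|=\rho$, we have $Z\le0$ by the monotonicity of $v$. Where $\tau=1$, we have $Z\le0$ because $v(y+e)-v(y)\le-\delta/2$. If $Z\le0$ throughout, then $y=0$ gives \eqref{hopf} with $c=\epsilon\beta$.

Suppose instead that $Z$ is positive somewhere. Replace the first $v$ in $Z$ by a sup-convolution $v^+$ and the second by an inf-convolution $v^-$, both uniformly close to $v$. The new function is semiconvex and has an interior maximum. So for each $\theta>0$ there is a point $(y,\tau)$ of the cylinder at which its Hessian is at most $\theta I$, and at which
\[
X=D^2v^+(y+\tau e)\in\bG_k,\qquad Y=D^2v^-(y)\notin\Gamma_k
\]
both exist. Let $\kappa=\epsilon\beta^2\exp(\beta(\tau-|y|^2/\rho^2))$, which is bounded below independently of $\theta$. For all $\xi\in\R^n$ and $s\in\R$,
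\[
X(\xi+se,\xi+se)-Y(\xi,\xi)+\kappa\Big[\Big(s-\frac{2y\cdot\xi}{\rho^2}\Big)^2-\frac{|\xi|^2}{2n}\Big]\le\theta(|\xi|^2+s^2).
\]
The choice $\xi=0$ gives $X(e,e)\le-(\kappa-\theta)$. Now average the choices $s=0$ and $s=-2\xi\cdot e$, using $\frac12[r^2+(r+2\xi\cdot e)^2]\ge(\xi\cdot e)^2$ for real $r$. We get
\begin{align*}
Y&\ge X^e+\kappa\,e\otimes e-\Big(\frac\kappa{2n}+3\theta\Big)I\\
&\ge\big[X^e+(\kappa-\theta)(e\otimes e-I/n)\big]+\Big(\frac\kappa{2n}-4\theta\Big)I .
\end{align*}
For small $\theta$, Lemma \ref{Lneg} gives $Y\in\Gamma_k$. This contradiction proves \eqref{hopf}.

\emph{Step 2.} Now let $v$ be as in the theorem. Let $\mathcal K$ be the closed convex hull of the essential range of $Dv$, and let $H(x)=\max_{p\in\mathcal K}p\cdot x$. We claim that for every unit vector $e$
\[
\lim_{R\to\infty}v(Re)/R=H(e).
\]
After subtracting a linear function we may assume $H(e)=0$, so that $v$ is nonincreasing in the direction $e$. If the claim fails, then $v(R_je)\le-2\delta R_j$ for some $\delta>0$ and some $R_j\to\infty$. For any fixed $x$ and large $j$, Step 1 applies to $y\mapsto v(x+R_jy)/R_j$, with a constant $c$ independent of $x$ and $j$. Hence $v(x+\tau e)\le v(x)-c\tau$ for all $x$ and all $\tau\ge0$. This gives $H(e)\le-c$, a contradiction.

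\emph{Step 3.} By Step 2 and the Lipschitz bound, $v(Rx)/R\to H(x)$ locally uniformly. Thus $H$ is a viscosity solution. Suppose $\dim\mathcal K\ge k$. After subtracting a linear function and rotating, we have $H(x)\ge c|x'|$ with $x'=(x_1,\dots,x_k)$. Then $|x'|^2$ touches $H$ from below at the origin and has Hessian in $\Gamma_k$, which is impossible.

So $\dim\mathcal K\le k-1$, and $v$ minus an affine function depends on only $k-1$ coordinates. The same is true of its sup-convolutions. Their Hessians lie almost everywhere in $\bG_k$ and have rank less than $k$, so they are nonnegative by Lemma \ref{Lalg}. The sup-convolutions are therefore convex, and so is $v$.
\end{proof}

We shall use Theorem \ref{TL} through the following consequence.

\begin{lemma}\label{Lflat}
Let $\Omega$ be a bounded Lipschitz domain and let $K_0,\eta>0$. There is $M_*=M_*(n,k,\Omega,K_0,\eta)$ with the following property. Suppose that $u\in C^2(\bar\Omega)$ satisfies $|Du|\le K_0$ and $\dist(D^2u,\partial\Gamma_k)\le K_0$ in $\Omega$, and that
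\begin{equation}\label{large}
M:=\sup_\Omega|D^2u|\ge M_*\Big(1+\sup_{\partial\Omega}|D^2u|\Big).
\end{equation}
Then for each $x\in\Omega$ there is a linear subspace $V$ with $\dim V\le k-1$ such that
\[
\dist\big(Du(y)-Du(x),V\big)\le\eta\qquad\text{for all }y\in\Omega\text{ with }|y-x|\le1/M .
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_j,x_j,M_j$ with $M_*=j$. On $\Omega_j=M_j(\Omega-x_j)$ put
\[
v_j(y)=M_j\big[u_j(x_j+y/M_j)-u_j(x_j)\big].
\]
Then $|Dv_j|\le K_0$, $|D^2v_j|\le1$ and $\dist(D^2v_j,\partial\Gamma_k)\le K_0/j$ in $\Omega_j$, and $|D^2v_j|\le1/j$ on $\partial\Omega_j$. Since $\Omega$ is a Lipschitz domain, the maps $Dv_j$ are uniformly Lipschitz on $\bar\Omega_j$.

Pass to a subsequence. Either $\dist(0,\partial\Omega_j)\to\infty$, and we put $\Omega_\infty=\R^n$; or, after a rotation, the $\Omega_j$ agree on larger and larger balls with epigraphs of uniformly Lipschitz functions, which converge to a Lipschitz epigraph $\Omega_\infty$. In both cases we may assume that $v_j\to v\in C^{1,1}(\bar\Omega_\infty)$, in the sense that $(v_j,Dv_j)(y_j)\to(v,Dv)(y)$ whenever $\bar\Omega_j\ni y_j\to y$. The limit is a viscosity solution in $\Omega_\infty$, so $D^2v\in\partial\Gamma_k$ almost everywhere there.

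In the second case we integrate $D^2v_j$ along Lipschitz curves in $\partial\Omega_j$. This shows that $Dv$ is constant on $\partial\Omega_\infty$. Hence $v$ agrees there, to first order, with an affine function, and we extend $v$ by this function. The extension is $C^{1,1}$ and has $D^2v\in\partial\Gamma_k$ almost everywhere in $\R^n$.

In both cases, then, $v$ is a Lipschitz entire viscosity solution. By Theorem \ref{TL}, $Dv-Dv(0)$ takes values in a subspace $V$ with $\dim V\le k-1$. For large $j$ this subspace has the required property at $x_j$, a contradiction.
\end{proof}

Solutions of \eqref{eq} satisfy the first two hypotheses of this lemma with a controlled $K_0$. Indeed, $A$ is bounded, and $W-tI\in\partial\Gamma_k$ for some $t$ with $0<t^k\le B$.

\section{Global second derivative estimates}\label{S4}

We first construct the nonlocal term. Since $\Omega$ is a Lipschitz domain, there are finitely many unit vectors $\tau_\alpha$, smooth functions $\chi_\alpha:\R^n\to[0,1]$, and constants $r_0,c_0>0$ such that:
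\begin{itemize}
\item[(i)] $x+t\tau_\alpha\in\Omega$ whenever $x\in\bar\Omega$, $\chi_\alpha(x)>0$ and $0<t\le r_0$;
\item[(ii)] for all $x\in\bar\Omega$ and $y\in\R^n$ there is $\alpha$ with $\chi_\alpha(x)=1$ and $|y\cdot\tau_\alpha|\ge c_0|y|$.
\end{itemize}
To obtain them, cover $\bar\Omega$ by finitely many patches, each interior or bounded by a Lipschitz graph. In each patch choose $n$ independent directions, taken from the inward cone if the patch meets the boundary.

Let $M=\sup_\Omega|D^2u|$ and assume $M\ge1/r_0$. Let $N\ge1$, $0<\rho\le1/N$ and $r=\rho/M$. Where $\chi_\alpha>0$, define
\[
z_\alpha(x)=\frac{u(x+r\tau_\alpha)-u(x)}r-D_{\tau_\alpha}u(x)+\rho\,(2\chi_\alpha(x)-1),\qquad t_\alpha=\max\{z_\alpha/\rho,0\}.
\]
The first two terms of $z_\alpha$ together are at most $rM/2=\rho/2$ in absolute value. So $t_\alpha\le\frac32$ everywhere, $t_\alpha\ge\frac12$ where $\chi_\alpha=1$, and $t_\alpha=0$ where $\chi_\alpha\le\frac14$. We extend $t_\alpha$ by zero and set
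\[
\Psi=N\rho^2\sum_\alpha t_\alpha^3\in C^2(\Omega)\cap C(\bar\Omega),\qquad \cG=N\sum_\alpha t_\alpha|Dz_\alpha|_F^2 .
\]

\begin{lemma}\label{LPsi}
There are $\rho_0>0$ and $C$, independent of $N$, $\rho$ and $M$, such that if $\rho\le\rho_0$ then $0\le\Psi\le1$ and
\[
\cL\Psi\ge2|D\Psi|_F^2+\cG-C\rho\,(M+\cE)-C\cT\quad\text{in }\Omega .
\]
\end{lemma}

\begin{proof}
The bound on $\Psi$ follows from $N\rho^2\le\rho$. Fix $\alpha$ and drop it from the notation. Let $x\in\Omega$ with $\chi(x)>0$, and put $y=x+r\tau$ and $h=Du(y)-Du(x)$, so that $|h|\le\rho$. All coefficients are evaluated at $x$. By the concavity of $F$ and the equation at $x$ and at $y$,
\[
F^{ij}\big(w_{ij}(y)-w_{ij}(x)\big)\ge F(W(y))-F(W(x))\ge\psi_{p_l}h_l-Cr-C|h|^2 .
\]
Also $A(y,u(y),Du(y))=A(x,u(x),Du(x)+h)+O(r)$. With \eqref{A3} we obtain
\[
\cL\big[u(\cdot+r\tau)-u\big](x)\ge-Cr\cT-C|h|^2-C|h|\,\cT^{1/2}|h|_F .
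\]
We divide by $r$ and note that $|h|^2/r\le\rho M$. Since
\begin{equation}\label{Dz}
Dz=h/r-D^2u\,\tau+2\rho D\chi ,
\end{equation}
we have $|h/r|_F^2\le C(|Dz|_F^2+\cE+\cT)$. Using \eqref{Ldu} as well, we get
\[
\cL z\ge-C\rho\,\big(M+\cE+|Dz|_F^2\big)-C\cT .
\]
As $N\rho\le1$ and $t_\alpha\le\frac32$, it follows that
\begin{align*}
\cL\Psi&=6\cG+3N\rho\sum_\alpha t_\alpha^2\cL z_\alpha\ge(6-C\rho^2)\cG-C\rho\,(M+\cE)-C\cT,\\
|D\Psi|_F^2&=9N^2\rho^2\Big|\sum_\alpha t_\alpha^2Dz_\alpha\Big|_F^2\le CN\rho^2\cG\le C\rho\,\cG .
\end{align*}
The lemma follows for $\rho_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We assume \eqref{large} and derive a contradiction when $M_*$ is large. Consider on $\bar\Omega$ the function
\[
Q=\log\la_1+\frac a2|Du|^2+b\phi+\Psi ,
\]
where $\phi$ is the barrier of Lemma \ref{Lbar}, $a,b\ge1$ and $\rho\le\min\{\rho_0,1/N\}$. The parameters will be fixed in the order $a,\epsilon,\delta,b,N,\rho,M_*$. The constants $c,C$ are independent of all of them.

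Let $Q$ attain its maximum at $x_0$. Since $0\le\Psi\le1$ and $|D^2u|\le C\la_1$, we have at $x_0$
\begin{equation}\label{theta}
\la_1\ge\theta M,\qquad \cE\ge c\,\theta M,
\end{equation}
where $\theta\in(0,1)$ depends on $a$ and $b$ but not on $N$ or $\rho$. If $M_*$ is large, \eqref{large} shows that $x_0\in\Omega$ and $\la_1(x_0)\ge1$. We rotate so that $W(x_0)=\operatorname{diag}(\la_1,\dots,\la_n)$, and we compute at $x_0$.

\emph{The largest eigenvalue.} Differentiate the equation twice in $x_1$. Since $D_{1l}u=\la_1\delta_{1l}+O(1)$,
\[
\cL D_{11}u\ge-F^{ij,lm}D_1w_{ij}D_1w_{lm}+\la_1^2\sum_iF^{ii}A_{ii}^{11}-C\la_1\cT-C\la_1^2 .
\]
Here the last term accounts for $\psi_{p_1p_1}\la_1^2$, which has no sign. By \eqref{reg}, $A_{ii}^{11}\ge0$ for $i>1$, so the second term is at least $-C\cE$. By \eqref{Ldu},
\[
\cL\big[A_{11}(x,u,Du)\big]=A_{11}^l\cL D_lu+O(\cE+\la_1\cT)=O(\cE+\la_1\cT).
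\]
As $\la_1\le C\cE$, we conclude that
\begin{equation}\label{Lw}
\cL w_{11}\ge-F^{ij,lm}D_1w_{ij}D_1w_{lm}-C\la_1(\cE+\cT).
\end{equation}

Let $\xi_i=D_1w_{ii}$, $\mathcal Q=-\partial_\xi^2\log S_k(\la)\ge0$ and $\Lambda=\la_1+n\la_k$, so that $\Lambda\ge\la_1-\la_n$. Then
\begin{equation}\label{third}
\begin{split}
-F^{ij,lm}D_1w_{ij}D_1w_{lm}&=\mathcal Q+\sum_{i\ne j}\frac{S_{k-2}(\la|ij)}{S_k}(D_1w_{ij})^2\\
&\ge\mathcal Q+\frac2\Lambda\sum_{i>1}(F^{ii}-F^{11})(D_1w_{1i})^2 .
\end{split}
\end{equation}

The function $\la_1$ need not be smooth, so we replace it by $\omega=W(\zeta,\zeta)/|\zeta|^2$, where
\[
\zeta(x)=e_1+\frac1{\Lambda}\sum_{i>1}\sum_jD_jw_{1i}(x_0)\,(x-x_0)_j\,e_i
\]
and $\Lambda$ is kept at its value at $x_0$. Then $\omega\le\la_1$, with equality at $x_0$. At that point $D\omega=Dw_{11}$ and
\begin{align*}
D_{jj}\omega&=D_{jj}w_{11}+\sum_{i>1}\Big(\frac4\Lambda-\frac{2(\la_1-\la_i)}{\Lambda^2}\Big)(D_jw_{1i})^2\\
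&\ge D_{jj}w_{11}+\frac2\Lambda\sum_{i>1}(D_jw_{1i})^2 .
\end{align*}
Multiply by $F^{jj}$, sum over $j$, and keep the terms with $j=1$ and $j=i$. With \eqref{Lw} and \eqref{third} this gives
\begin{equation}\label{Lom}
\cL\log\omega\ge\frac{\mathcal Q}{\la_1}+\frac2{\Lambda\la_1}\sum_{i>1}F^{ii}\big[(D_iw_{1i})^2+(D_1w_{1i})^2\big]-|D\log\omega|_F^2-C(\cE+\cT).
\end{equation}

\emph{The maximum principle.} The function $Q$, with $\omega$ in place of $\la_1$, has a local maximum at $x_0$. Its gradient vanishes there, so
\begin{equation}\label{crit}
(D_i\log\omega)^2\le2(D_i\Psi)^2+Ca^2(\la_i^2+1)+Cb^2 .
\end{equation}
By \eqref{bar}, \eqref{Ldu} and Lemma \ref{LPsi}, we also have
\begin{equation}\label{max}
0\ge\cL\log\omega+2|D\Psi|_F^2+\cG+\Big(\frac a2-C\Big)\cE+(b\epsilon_1-Ca)\cT-Cb-C\rho M .
\end{equation}
Put $\epsilon=1/(4a^2)$. Let $\delta\le\epsilon/(2n)$ be so small that Lemma \ref{Lcon} applies.

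\emph{Case 1: $\la_k\le\delta\la_1$.} Here $\Lambda\le(1+\epsilon/2)\la_1$. The third derivatives of $u$ commute, so
\[
D_iw_{1i}=\xi_i+O(\la_1),\qquad D_1w_{1i}=D_iw_{11}+O(\la_1).
\]
Hence the first two terms on the right of \eqref{Lom} are at least
\[
\frac{1-\epsilon}{\la_1}\Big(\mathcal Q+\frac2{\la_1}\sum_{i>1}F^{ii}\xi_i^2\Big)+2(1-\epsilon)\sum_{i>1}F^{ii}(D_i\log\omega)^2-\frac C\epsilon\cT .
\]
By Lemma \ref{Lcon}, the first term here is at least $(1-\epsilon)^2F^{11}(D_1\log\omega)^2$. Using \eqref{crit} and $F^{11}\la_1^2\le\cE$, we obtain
\begin{align*}
\cL\log\omega&\ge-2\epsilon F^{11}(D_1\log\omega)^2-C\cE-\frac C\epsilon\cT\\
&\ge-2|D\Psi|_F^2-C\Big(1+\frac{b^2}{\la_1^2}\Big)\cE-Ca^2\cT .
\end{align*}
Then \eqref{max} gives
\[
0\ge\Big(\frac a2-C-\frac{Cb^2}{\la_1^2}\Big)\cE+(b\epsilon_1-Ca^2)\cT-Cb-C\rho M .
\]
Fix $a$ so that $a/2-C\ge2$; this fixes $\epsilon$ and $\delta$. Then fix $b$ so that $b\epsilon_1\ge Ca^2$; this fixes $\theta$. For $M_*$ large, \eqref{theta} now yields
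\[
c\,\theta M\le\cE\le Cb+C\rho M .
\]
This is impossible if $\rho\le\rho_1:=c\theta/(2C)$ and $M_*$ is large. Note that $\rho_1$ does not depend on $N$.

\emph{Case 2: $\la_k>\delta\la_1$.} We discard the first two terms on the right of \eqref{Lom} and use \eqref{crit}, to get
\[
\cL\log\omega\ge-2|D\Psi|_F^2-Ca^2\cE-C(a^2+b^2)\cT .
\]
By \eqref{ET} and \eqref{theta}, $\cT\le C\delta^{-2}\cE$ and $1+M\le C\theta^{-1}\cE$. So \eqref{max} gives
\begin{equation}\label{Gup}
\cG\le C_1\cE ,
\end{equation}
where $C_1$ depends on $a,b,\delta$ but not on $N$ or $\rho$.

To bound $\cG$ from below, apply Lemma \ref{Lflat} at $x_0$ with $\eta=\frac14c_0\delta\theta\rho$. This is allowed when $M_*$ is large in terms of $\rho$. Let $V$ be the resulting subspace. Since $\dim V\le k-1$, there is a unit vector $\nu\perp V$ in the span of $e_1,\dots,e_k$, and it satisfies $|W\nu|\ge\la_k$. By (ii) there is $\alpha$ with $\chi_\alpha(x_0)=1$ and $|W\nu\cdot\tau_\alpha|\ge c_0\la_k$.

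The increment $h=Du(x_0+r\tau_\alpha)-Du(x_0)$ satisfies $|h\cdot\nu|\le\eta$, because $r\le1/M$. Moreover $\eta/r=\frac14c_0\delta\theta M\le\frac14c_0\la_k$. Thus, by \eqref{Dz},
\[
|\nu\cdot Dz_\alpha|\ge c_0\la_k-\eta/r-C\ge\tfrac12c_0\la_k
\]
for $M_*$ large. As $t_\alpha(x_0)\ge\frac12$ and $F^{11}$ is the least eigenvalue of $F^{ij}$, \eqref{ET} gives
\[
\cG\ge cNF^{11}\la_k^2\ge cN\delta^2\cE .
\]
This contradicts \eqref{Gup} once we fix $N\ge1$ with $cN\delta^2>C_1$.

Finally we fix $\rho=\min\{\rho_0,\rho_1,1/N\}$, and then $M_*$ so large that all the requirements above are met. Both cases are then impossible. Hence \eqref{large} fails, and \eqref{main} holds with $C=M_*$.
\end{proof}

\begin{remark}
If $A$ is independent of $z$, hypothesis \eqref{adm} may be omitted from Theorem \ref{T1}, at the price of a constant that depends on $A$ and $\Omega$ in an unspecified way. Indeed, if there is any solution at all, then some function in $C^2(\bar\Omega)$ is admissible in $\bar\Omega$. We may fix one such function as $\ul u$ for all solutions.
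\end{remark}

\section{Boundary estimates for second derivatives}\label{S5}

To prove Theorem \ref{T2} it remains to bound $D^2u$ on $\partial\Omega$. The argument is that of \cite[Section 4]{JTY}, which builds on \cite{CNS} and on Trudinger's method \cite{Tr} for the double normal derivative. We give it in a form which makes clear that the convexity of $B$ plays no role. Let $d$ be the distance to $\partial\Omega$ and $\nu$ the inner unit normal.

\begin{lemma}\label{Lbd}
Let $x_0\in\partial\Omega$, $R>0$ and $U=\Omega\cap B_R(x_0)$. Suppose that $w\in C^2(U)\cap C^1(\bar U)$ satisfies $w(x_0)=0$ and
\[
\cL w\ge-C_0\cT\ \text{ and }\ w\le C_0\quad\text{in }U,\qquad w\le C_0|x-x_0|^2\quad\text{on }\partial\Omega\cap B_R(x_0).
\]
Then $D_\nu w(x_0)\le C$, where $C$ depends also on $C_0$ and $R$.
\end{lemma}

\begin{proof}
Let $\Phi=\phi-1-td+Nd^2$ in the strip $\{d\le t/N\}$. Since $\ul u\le u$, we have $\Phi\le0$ there, and $\Phi=0$ on $\partial\Omega$. As $|\cL d|\le C\cT$, for small $t$ the inequalities \eqref{bar} and \eqref{ET} give
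\[
\cL\Phi\ge\tfrac12\epsilon_1\cT-C+cN/\la_1 .
\]
At points where $\frac14\epsilon_1\cT<C$, the eigenvalue $\la_1$ is bounded, by \eqref{ET}. Hence $\cL\Phi\ge\frac14\epsilon_1\cT$ in the strip if $N$ is large.

We may assume $R\le t/N$. Choose first $\beta$ and then $\alpha$ large. The maximum principle gives $w+\alpha\Phi-\beta|x-x_0|^2\le0$ in $U$. Equality holds at $x_0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Extend $\varphi$ to a $C^4$ function on $\bar\Omega$. Let $\nabla$ be the covariant derivative of $\partial\Omega$, and $\mathrm{II}$ its second fundamental form with respect to $\nu$. The restriction of $W$ to the tangent space at $x\in\partial\Omega$ is $W'(x)=Y(x,D_\nu u(x))$, where
\[
Y(x,s)=\nabla^2\varphi-s\,\mathrm{II}-A'(x,\varphi,\nabla\varphi+s\nu)
\]
and $A'$ is the tangential part of $A$. So the double tangential derivatives are bounded.

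\emph{Mixed derivatives.} Take a boundary point as origin, with $\nu(0)=e_n$ and with $\partial\Omega$ given locally by $x_n=\gamma(x')$. For $\alpha<n$ let
\[
T=D_\alpha+\sum_{\beta<n}\gamma_{\alpha\beta}(0)(x_\beta D_n-x_nD_\beta).
\]
The matrices $F^{ij}$ and $W$ commute, so \eqref{Ldu} gives $|\cL T(u-\varphi)|\le C\cT$. Also $|T(u-\varphi)|\le C|x|^2$ on $\partial\Omega$ near $0$. Lemma \ref{Lbd}, applied to $\pm T(u-\varphi)$, gives $|D_{\alpha n}u(0)|\le C$.

\emph{The double normal derivative.} For a symmetric $(n-1)\times(n-1)$ matrix $X$, put
\[
m(X)=\sup\{t:X-tI\in\Gamma_{k-1}\}.
\]
This function is concave, nondecreasing and positively homogeneous of degree one, and $m(X+tI)=m(X)+t$. Let $m(W')$ attain its minimum $m_0>0$ over $\partial\Omega$ at $x_0$. We claim that $m_0\ge c$, and we may assume $m_0<\delta_0/2$.

Use an orthonormal tangent frame near $x_0$. There is a matrix $P\ge0$ of trace one such that $m(X)\le\operatorname{tr}(PX)$ for all $X$, with equality at $X=W'(x_0)$. The function $g(x,s)=\operatorname{tr}(PY(x,s))$ has controlled $C^2$ norm, and it is concave in $s$ by \eqref{reg}. With $s_0=D_\nu u(x_0)$ and $\ul s=D_\nu\ul u(x_0)$, we have $0\le s_0-\ul s\le C$ and
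\[
g(x,D_\nu u(x))\ge m_0=g(x_0,s_0),\qquad g(x_0,\ul s)\ge\delta_0 .
\]
The last inequality follows from \eqref{adm}. By concavity $g_s(x_0,s_0)\le-c$, and so $g_s(x,s_0)\le-c/2$ in a neighbourhood of $x_0$ of controlled size. Concavity then gives, on $\partial\Omega$ in this neighbourhood,
\[
D_\nu u(x)\le s_0+\frac{g(x,s_0)-m_0}{-g_s(x,s_0)} .
\]
The numerator is $C^2$ and vanishes at $x_0$, and the denominator is $C^1$. Choose coordinates with $\nu(x_0)=e_n$, and recall that $Du=\nabla\varphi+(D_\nu u)\nu$ on $\partial\Omega$. We obtain
\[
D_nu(x)\le D_nu(x_0)+\ell\cdot(x-x_0)+C|x-x_0|^2\quad\text{on }\partial\Omega\text{ near }x_0,
\]
for some vector $\ell$ with $|\ell|\le C$. By \eqref{Ldu} and Lemma \ref{Lbd}, $D_{nn}u(x_0)\le C$.

Since $\operatorname{tr}W>0$, the matrix $W(x_0)$ is now bounded. As $S_k[W]\ge c$, it lies in a fixed compact subset of $\Gamma_k$, and therefore $m_0\ge c$. This proves the claim.

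It follows that $S_{k-1}[W']\ge c$ on all of $\partial\Omega$. The equation there reads $W(\nu,\nu)S_{k-1}[W']=O(1)$, because all other entries of $W$ are bounded. So $\sup_{\partial\Omega}|D^2u|\le C$, and Theorem \ref{T1} completes the proof.
\end{proof}

\begin{remark}
The boundary estimate uses $\ul u$ only near $\partial\Omega$. One may therefore use one function for Theorem \ref{T1} and another for the boundary estimate, as is done with a supersolution and a subsolution in \cite[Section 5]{JTY}.
\end{remark}

\section{Classical solvability}\label{S6}

\begin{proof}[Proof of Theorem \ref{T3}]
For $0\le t\le1$ replace $B$ by
\[
B_t(x,p)=tB(x,p)+(1-t)S_k[D^2\ul u-A(x,D\ul u)].
\]
Then $\ul u$ is a subsolution for every $t$ and a solution for $t=0$. The linearized operators have no zero order term, so they are invertible. The comparison principle gives uniqueness. By Theorem \ref{T2}, the Evans--Krylov estimates and the method of continuity \cite[Chapter 17]{GT}, it suffices to bound $|u|_1$ uniformly in $t$ for smooth admissible solutions $u$.

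By comparison $u\ge\ul u$. Since $-A(x,0)\notin\Gamma_k$, the function $u$ has no interior maximum, so $u\le\max\varphi$. Admissibility gives $\Delta u\ge-C(1+|Du|^2)$, and hence $\Delta\exp(Cu)\ge-C'$. We compare $\exp(Cu)$ with the solution of the corresponding Poisson problem, and use $\ul u$ as a lower barrier. This gives a constant $L_0$ with
\[
|u(x)-u(y)|\le L_0|x-y|\qquad\text{for }x\in\bar\Omega,\ y\in\partial\Omega .
\]

Fix $N\ge1$ that bounds the oscillation of $u$, and let $\omega(s)=N\log(1+Ls)$ with $L\ge3L_0$. Suppose that $u(x)-u(y)-\omega(|x-y|)$ has a positive maximum at $(x,y)\in\bar\Omega\times\bar\Omega$, and let $s=|x-y|>0$. Then $1+Ls<3$, so $\omega(s)/s\ge\omega'(s)\ge L/3$. Hence both points are interior.

Put $e=(x-y)/s$, $X=D^2u(x)$, $Y=D^2u(y)$ and $\kappa=-\omega''(s)=\omega'(s)^2/N$. Then $Du(x)=Du(y)=\omega'(s)e$, and
\[
X(\xi+\tau e,\xi+\tau e)-Y(\xi,\xi)+\kappa\tau^2\le0\qquad\text{for all }\xi\in\R^n,\ \tau\in\R .
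\]
As in the proof of Theorem \ref{TL}, this gives $X(e,e)\le-\kappa$ and $Y\ge X^e+2\kappa\,e\otimes e$.

Let $\epsilon=1/(8n)$. For $L$ large, the growth condition gives $|A|+B_t^{1/k}\le\epsilon\kappa$ at both points. In particular $X+\epsilon\kappa I\in\Gamma_k$. Lemma \ref{Lneg}, applied to this matrix with $\kappa/2$ in place of $\kappa$, shows that
\[
Y-A(y,Du(y))-\Big(\frac1{2n}-2\epsilon\Big)\kappa I\in\bG_k .
\]
Therefore $B_t^{1/k}\ge2\epsilon\kappa$ at $y$, a contradiction. So $u(x)-u(y)\le\omega(|x-y|)$ for all $x,y$, and $|Du|\le NL$.
\end{proof}

\end{document}
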